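\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{Algebraic decay of enstrophy dissipation for damped and driven Navier-Stokes equations in ${\mathbb R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We study the damped and driven Navier-Stokes equations in $\R^2$ with arbitrary positive damping and a force with H\"older continuous curl. We prove that the velocity is eventually Lipschitz, uniformly in the viscosity $\nu$, and that the long time enstrophy dissipation is bounded by a positive power of $\nu$. No single power works for all forces: for each $\epsilon>0$ there is a smooth, compactly supported, time independent force for which the dissipation is at least $\nu^\epsilon$ at all small viscosities.

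\medskip
\noindent{\bf key words} Inviscid limit, enstrophy dissipation, Ekman damping, Lagrangian chaos.

\section{Introduction}

Linear friction changes the small scales of a two dimensional flow. Vorticity needs time to travel from the scale of the force to the scale of viscosity, and friction removes part of it on the way. The quantity that measures what arrives is the long time average of the enstrophy dissipation. Its largest value over all initial velocities of finite energy is
$$
\chi(\nu)=\sup_{u_0}\ \limsup_{t\to\infty}\frac{\nu}{t}\int_1^t\|\nabla\omega(s)\|^2_{L^2(\R^2)}ds .
$$
Bernard (\cite{bernard}) suggested that the dissipation vanishes with $\nu$. A heuristic theory based on the exponential separation of trajectories predicts power laws, with exponents that depend on the ratio of the damping to the stretching rates of the flow (\cite{nam}, \cite{tsang}).

Constantin and Ramos (\cite{cr}) proved that the averaged dissipation tends to zero for forces in $W^{1,1}\cap W^{1,\infty}$ and initial vorticities in $L^1\cap L^\infty$. Their approach was carried over to random forces (\cite{bf}) and to the quasi-geostrophic equation (\cite{ctv}). The most general form of their theorem that we know is due to Wagner (\cite{wagner}), who treats the $p$-enstrophies, ensembles of initial data and convergent families of forces. These proofs are by compactness and give no rate. Rates are available on finite time intervals (\cite{cde}), with exponents that deteriorate as the interval grows.

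The obstacle is that a bounded vorticity gives only a log-Lipschitz velocity. Uniform control of the modulus of continuity of the vorticity is known when the damping is large compared to the force (\cite{bb}, \cite{bfz}). For general damping, Chepyzhov and Zelik (\cite{cz}) pointed out that no bound better than $\omega\in L^\infty$ was available on the attractor of the damped Euler equations.

We remove this obstacle. Let $\gamma>0$ be the damping, and let the curl $g$ of the force be H\"older continuous with exponent $\sigma$. Put
\be\label{alpha}
G=\|g\|_{L^1}+\|g\|_{L^\infty}+[g]_\sigma,\qquad \alpha=\frac{\sigma}{4}\,e^{-C_*G/\gamma^2},
\ee
where $C_*$ is an absolute constant. With no smallness assumption, and without averaging in time, we prove that every solution obeys
\be\label{main1}
\limsup_{t\to\infty}\|\nabla u(t)\|_{L^\infty}\le\frac\gamma\alpha,\qquad
\limsup_{t\to\infty}\nu\|\nabla\omega(t)\|_{L^2}^2\le\frac{CG^2}{\alpha\gamma}\Big(\frac\nu\gamma\Big)^{\alpha}.
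\ee
Some regularity of $g$ beyond the hypotheses of (\cite{cr}) is necessary for a power law. One may then ask whether smooth forces share a common exponent. They do not. For every $\gamma>0$ and $\epsilon>0$ we construct $f\in C_0^\infty(\R^2)$, independent of time and of $\nu$, such that
\be\label{main2}
\chi(\nu)\ge\nu^\epsilon\qquad\text{for all sufficiently small }\nu .
\ee
Thus the decay is always at least algebraic, and the exponent is not universal. We do not determine how the best exponent depends on $G/\gamma^2$. The solutions that give (\ref{main2}) have initial data that depend on $\nu$, with vorticities bounded in $L^1\cap L^\infty$.

The second section fixes the notation and contains two linear estimates. The third section proves the Lipschitz bound. We use the classical two point estimate of Wolibner and Yudovich (see \cite{mb}) and, as in (\cite{knv}), work with the whole modulus of continuity. The new observation is that the asymptotic modulus at one scale is controlled by the larger scales only. The estimate can therefore be integrated from large to small scales, and it closes for any damping.

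The fourth and fifth sections prepare the lower bound. The difficulty is that the vorticity is not passive and that a steady force must produce its own time dependence. (For a passive scalar in a prescribed time periodic flow, see \cite{lm}.) In the fourth section we construct a radial vortex with a nondegenerate Hopf bifurcation (\cite{js}). It is obtained by smoothing a discontinuous unstable profile, a device also used in (\cite{cfms}) for Vishik's theorem. In the fifth section we add a very small steady structure inside the shear layer of this vortex and construct time periodic solutions for all small $\nu$.

The sixth section contains the main results, Theorems \ref{upper} and \ref{lower}. The oscillation of the vortex sweeps the fluid back and forth over the small structure, and particles receive a kick at each turning point. This is the way the standard map arises in a modulated standing wave (\cite{gsz}). A curve crossing argument in the manner of (\cite{ky}) then bounds the variation of the vorticity from below.

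\section{The setup}

The equations are
\be\label{ns}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\gamma u+\nabla p=f,\qquad\nabla\cdot u=0,
\ee
with $\gamma>0$ and a time independent $f\in W^{1,1}(\R^2)\cap W^{1,\infty}(\R^2)$. The vorticity $\omega=\nabla^\perp\cdot u$ solves
\be\label{vort}
\partial_t\omega+u\cdot\nabla\omega+\gamma\omega-\nu\Delta\omega=g,\qquad u=K\omega:=\nabla^\perp\Delta^{-1}\omega,
\ee
where $\nabla^\perp=(-\partial_2,\partial_1)$ and $g=\nabla^\perp\cdot f$. We assume that the H\"older seminorm $[g]_\sigma$ is finite for some $0<\sigma\le1$. We write $\|\cdot\|_r$ for the norm of $L^r(\R^2)$ and $\langle a,b\rangle=\int ab\,dx$, without complex conjugation. Matrices are measured in the operator norm.

For $\nu>0$ and divergence-free $u_0\in L^2$ there is a unique global solution. Its vorticity belongs to $L^2\cap L^\infty$ for $t>0$, and the usual $L^r$ estimates (see \cite{cr}) give
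\be\label{basic}
\limsup_{t\to\infty}\|\omega(t)\|_r\le\|g\|_r/\gamma\le G/\gamma,\qquad r=2,\infty .
\ee
A bounded solution of $(\partial_t+u\cdot\nabla+\gamma-\nu\Delta)\theta=H$, with bounded log-Lipschitz $u$, is given by the Feynman-Kac formula
\be\label{fk}
\theta(t,x)={\mathbb E}\Big\{e^{-\gamma T}\theta(t-T,X_T)+\int_0^Te^{-\gamma s}H(t-s,X_s)ds\Big\},
\ee
where $dX_s=-u(t-s,X_s)ds+\sqrt{2\nu}\,dW_s$ and $X_0=x$. When two paths are driven by the same Brownian motion $W$, the noise cancels in their difference. We denote by $\mu_\theta(r)=\sup_{|x-y|\le r}|\theta(x)-\theta(y)|$ the modulus of continuity of $\theta$.

\begin{lemma}\label{bs}
There is an absolute constant $C_1$ such that, for $r=|x-y|$,
$$
|K\theta(x)-K\theta(y)|\le C_1r\Big(\|\theta\|_2+\|\theta\|_\infty+\int_{\min(r,1)}^1\mu_\theta(\rho)\frac{d\rho}\rho\Big).
$$
\end{lemma}

\pf By subdividing the segment we may assume $r\le1/2$. In the Biot-Savart integral, the region $|z-x|\le2r$ contributes at most $Cr\|\theta\|_\infty$. Outside this region we replace the difference of the kernels by its first order Taylor term. The error is $O(r^2|z-x|^{-3})$ and contributes the same amount. The gradient of the kernel is $O(|z-x|^{-2})$ and has zero mean on circles centered at $x$. So we may replace $\theta(z)$ by $\theta(z)-\theta(x)$ on $2r<|z-x|<1$. On $|z-x|\ge1$ we use the Schwarz inequality. $\quad\Box$

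\begin{lemma}\label{lin}
Let $u$ be bounded and divergence-free with $\|\nabla u\|_\infty\le\Lambda$, and let $\theta$ be a bounded solution of $(\partial_t+u\cdot\nabla+\gamma-\nu\Delta)\theta=H$ on $\R\times\R^2$. For every $\ell>0$,
$$
\|\nabla K\theta\|_\infty\le\frac C\gamma\Big(1+\frac\Lambda\gamma\Big)\|H\|_{(\ell)},
$$
where $\|H\|_{(\ell)}=\sup_t\big(\ell^{-2}\|H\|_1+\|H\|_\infty+\ell^{1/2}[H]_{1/2}\big)$ and $C$ is absolute.
\end{lemma}

\pf We rescale $x$ so that $\ell=1$. Then $\|\theta\|_2+\|\theta\|_\infty\le2\|H\|_{(1)}/\gamma$, and (\ref{fk}) gives
$$
\mu_\theta(r)\le2\|H\|_{(1)}\int_0^\infty e^{-\gamma s}\min\big(1,(re^{\Lambda s})^{1/2}\big)ds .
$$
The integral of the minimum against $dr/r$ over $(0,1)$ is at most $2+\Lambda s$. Lemma \ref{bs} concludes the proof. $\quad\Box$

\section{Uniform regularity}

Applied to $\omega$ itself, Lemma \ref{lin} bounds $\nabla u$ only if $G/\gamma^2$ is small. In general we must use a different stretching rate at each scale. We take $C_*=5C_1$ in (\ref{alpha}).

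\begin{thm}\label{reg}
For every $\nu>0$ and every solution of (\ref{ns}) of finite energy,
$$
\limsup_{t\to\infty}\|\nabla u(t)\|_\infty<\frac\gamma\alpha,\qquad
\limsup_{t\to\infty}\mu_{\omega(t)}(r)\le\frac{4G}\gamma r^\alpha\quad(0<r\le1).
$$
If $\nu\ge0$ and $\omega$ is a solution of (\ref{vort}) that is defined for all $t\in\R$ and bounded in $L^2\cap L^\infty$, then the same bounds hold at every time.
\end{thm}

\pf Let $\mu(r)=\limsup_{t\to\infty}\mu_{\omega(t)}(r)$. By (\ref{basic}), $\mu\le2G/\gamma$. Define
$$
\Lambda(r)=\Lambda_0+C_1\int_{\min(r,1)}^1\mu(\rho)\frac{d\rho}\rho,\qquad\Lambda_0=\frac{2C_1G}\gamma+\frac{4\gamma}\sigma .
$$
Fix $0<r\le1$. By dominated convergence, $\int_r^1(\mu_{\omega(t)}-\mu)_+\,d\rho/\rho\to0$. Lemma \ref{bs} and (\ref{basic}) therefore show that, for all large $t$,
$$
|u(t,x)-u(t,y)|\le|x-y|\,\Lambda(|x-y|)\qquad\text{whenever }|x-y|\ge r .
$$
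Let $R'=R\Lambda(R)$, $R(0)=r$. For fixed $T$ and large $t$, two paths in (\ref{fk}) that start within distance $r$ stay within distance $R(s)$ for $s\le T$. Letting first $t$ and then $T$ tend to infinity, we obtain
$$
\mu(r)\le2G\int_0^\infty e^{-\gamma s}\min(1,R(s)^\sigma)\,ds .
$$
The function $R$ reaches $1$ at the time
$$
T(r)=\int_r^1\frac{d\rho}{\rho\Lambda(\rho)} .
$$
Because $R'\ge\Lambda_0R$ and $\sigma\Lambda_0\ge2\gamma$, we have $R(s)^\sigma\le e^{-2\gamma(T(r)-s)}$ for $s\le T(r)$. Hence
\be\label{mu}
\mu(r)\le\frac{4G}\gamma e^{-\gamma T(r)} .
\ee
We insert this in the definition of $\Lambda$ and use $T$ as the variable of integration:
$$
\log\frac{\Lambda(r)}{\Lambda_0}=C_1\int_r^1\frac{\mu(\rho)\,d\rho}{\rho\Lambda(\rho)}\le\frac{4C_1G}\gamma\int_0^{T(r)}e^{-\gamma T}dT\le\frac{4C_1G}{\gamma^2}.
$$
Since $\Lambda_0\le4\gamma\sigma^{-1}e^{C_1G/\gamma^2}$, it follows that $\Lambda(r)\le\gamma/\alpha$ for all $r$. Then $\gamma T(r)\ge\alpha\log(1/r)$, and (\ref{mu}) is the second assertion.

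For fixed $\nu>0$, the terms $u\omega$ and $g-\gamma\omega$ are uniformly bounded for large $t$. Duhamel's formula for the heat equation then bounds $[\omega(t)]_{1/2}$ for large $t$. This bound depends on $\nu$, but it allows us to use Fatou's lemma on the whole interval $(0,1)$. Lemma \ref{bs} gives
$$
\limsup_{t\to\infty}\|\nabla u(t)\|_\infty\le\frac{2C_1G}\gamma+C_1\int_0^1\mu(\rho)\frac{d\rho}\rho<\Lambda(0+)\le\frac\gamma\alpha .
$$
For solutions defined on all of $\R$ we repeat the proof with $\sup_{t\in\R}$ in place of $\limsup$. Fatou's lemma is then not needed. When $\nu=0$, formula (\ref{fk}) holds because a Yudovich solution is transported by its flow. $\quad\Box$

\medskip
\noindent{\bf Remark.} The case $\nu=0$ says that the bounded complete trajectories of the damped Euler equations, which form the attractor, are bounded in $C^{1,\alpha}$ for every $\gamma>0$.

\section{An unstable vortex}

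We use polar coordinates $(r,\vartheta)$ and say that a function has mode $m$ if it is $e^{im\vartheta}$ times a radial function. Let $\Omega(r)$ be smooth, constant near $0$, and zero for $r\ge3$. The vortex $U=\Omega(r)x^\perp$ has vorticity $Z=r^{-1}(r^2\Omega)'$. We put
$$
B(\theta,\theta')=-K\theta\cdot\nabla\theta'-K\theta'\cdot\nabla\theta,\qquad L\theta=B(Z,\theta).
$$
On the functions of mode $m$ in $L^{5/4}$, the operator $L$ is a compact perturbation of multiplication by $-im\Omega$. Thus, if $\Rea\mu>0$ and $\mu$ is not an eigenvalue on that mode, then $\mu-L$ is invertible there. The inverse preserves smoothness, and preserves support in any rotation invariant closed set containing $\supp\nabla Z$.

Suppose that $L\theta_1=\lambda\theta_1$, where $\theta_1$ has mode $2$ and $\lambda=\gamma_*-i\tau_*$, $\gamma_*>0$. Let $\theta^*$ be an eigenfunction of the transpose of $L$, of mode $-2$, with $\langle\theta^*,\theta_1\rangle=1$. We define $\theta_0$ and $\theta_2$, of modes $0$ and $4$, and the Landau coefficient $\kappa$ by
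\be\label{landau}
\begin{gathered}
\gamma_*\theta_0=B(\theta_1,\bar\theta_1),\qquad(\gamma_*-2i\tau_*-L)\theta_2=\tfrac12B(\theta_1,\theta_1),\\
\kappa=\langle\theta^*,B(\theta_1,\theta_0)+B(\bar\theta_1,\theta_2)\rangle .
\end{gathered}
\ee

\begin{prop}\label{vortex}
For every large $A$ there is a vortex for which these objects exist and have the following properties.
\begin{enumerate}
\item[(1)] $\Omega=\frac A2(r^{-2}-1)$, hence $Z=-A$, near $r=1$. Moreover $\|\nabla U\|_\infty\le CA$, with $C$ independent of $A$.
\item[(2)] As $A\to\infty$, $\lambda\to(\sqrt3-i)/2$, and at the point $x_0=(0,1)$
$$K\theta_1(x_0)=\big(-A(1+o(1)),\ \lambda(1+o(1))\big).$$
\item[(3)] For integers $k,m$, the number $\gamma_*+ik\tau_*$ is an eigenvalue on the mode $m$ only if $(k,m)=\pm(-1,2)$. These two eigenspaces are one dimensional.
\item[(4)] $\Rea\kappa\ne0$.
\end{enumerate}
\end{prop}

\pf On radial functions $L=0$, and negative modes are obtained by conjugation. Let $m\ge1$. We write the eigenvalue as $-imc$, $\Ima c>0$, and the stream function as $r(\Omega-c)\zeta(r)e^{im\vartheta}$. The eigenvalue problem becomes $\theta=Z'\zeta e^{im\vartheta}$ together with the Rayleigh equation
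\be\label{ray}
\big(r^3(\Omega-c)^2\zeta'\big)'=(m^2-1)r(\Omega-c)^2\zeta .
\ee
Let $\zeta$ be the solution equal to $r^{m-1}$ near $0$. Outside the support of $\Omega$ it equals $D_mr^{m-1}+E_mr^{-m-1}$. The eigenvalues correspond to the zeros of $D_m(c)$, and their eigenspaces are one dimensional. Note that $D_1=1$.

At a zero of $D_m$ we have $E_m\ne0$. Multiplying (\ref{ray}) by $\bar\zeta$ and integrating gives Howard's bound $|c|\le\max|\Omega|$. With ${\cal E}=r^3(\zeta')^2+(m^2-1)r\zeta^2$ we also have
\be\label{ids}
\begin{gathered}
\int r^2Z'\zeta^2dr=-2\int(\Omega-c){\cal E}dr,\\
mc^2E_m\dot D_m=\int(\dot\Omega-\dot c)(\Omega-c){\cal E}dr .
\end{gathered}
\ee
The first identity follows on multiplying (\ref{ray}) by $\zeta/(\Omega-c)$ and using $r^2Z'=(r^3\Omega')'$. In the second, the dot denotes a variation of $\Omega$ and $c$. It follows on multiplying the varied equation by $\zeta$ and integrating by parts twice. For $m=2$, the symmetry of $\Delta^{-1}$ shows that $r\zeta e^{-2i\vartheta}$ is an eigenfunction of the transpose. So we take
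$$
\theta_1=Z'\zeta e^{2i\vartheta},\qquad\theta^*=\frac{r\zeta e^{-2i\vartheta}}{\cal N},\qquad{\cal N}=2\pi\int r^2Z'\zeta^2dr,
$$
provided ${\cal N}\ne0$.

Fix a smooth function $\Pi$ with $|\Pi|\le1$, $\Pi(t)=t$ near $0$, $\Pi=1$ for $t\ge2$ and $\Pi=0$ for $t\le-2$. The profile $\Omega_A=\Pi(\frac A2(r^{-2}-1))$ satisfies (1), and it converges boundedly almost everywhere to ${\bf 1}_{r<1}$. We view (\ref{ray}) as a first order system for $\zeta$ and $r^3(\Omega-c)^2\zeta'$ on $[\frac12,3]$. Its coefficients converge in $L^1$, so both unknowns converge uniformly. Consequently
$$
D_m(c)\to\frac{(m-1)(1-c)^2+(m+1)c^2}{2mc^2}
$$
locally uniformly in the upper half plane. For $m\ge2$ the limit has exactly one zero there. It is simple, and $-imc=\frac12(\sqrt{m^2-1}-i(m-1))$. Hurwitz's theorem and Howard's bound give, for large $A$, a simple zero of $D_2$ with $\lambda\to(\sqrt3-i)/2$, and they give (3) for $|m|\le5$. Moreover $\zeta(1)\to1$, $E_2\to1$, $\zeta'(1)$ stays bounded, and by (\ref{ids})
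\be\label{norm}
{\cal N}\to-4\pi\big((1-c)-3c\big)\big|_{c=(1+i\sqrt3)/4}=4\pi i\sqrt3 .
\ee
With $\phi=r(\Omega-c)\zeta$ we have $K\theta_1(x_0)=(\phi'(1),2i\phi(1))$. Since $\Omega(1)=0$ and $\Omega'(1)=-A$, this gives (2).

We now fix $A$ and take $\Omega=\Omega_A+\eta\Omega_1$ with small real $\eta$. This preserves what has been proved. We choose a real $\Omega_1\in C_0^\infty(2,3)$ whose moments $I_j=\int\Omega_1r^{-j}dr$ vanish for $j=5,9,11$ and for no other positive integer $j$. This is possible by Baire's theorem, because the powers of $r$ are linearly independent. The vorticity $Z_1=r^{-1}(r^2\Omega_1)'$ satisfies
\be\label{mom}
\int Z_1|x|^{-j-1}dx=2\pi(j+1)I_j .
\ee
From now on the dot is the derivative at $\eta=0$. At $\eta=0$ and at a zero of $D_m$ we have ${\cal E}=2m(m+1)E_m^2r^{-2m-1}$ for $r\ge2$. So (\ref{ids}) and $I_5=0$ give $\dot\lambda=0$. For $m\ge6$ and integer $k$, consider $D_m$ evaluated at $c=i(\gamma_*+ik\tau_*)/m$. It is a real analytic function of $\eta$. If it vanishes at $\eta=0$, then by (\ref{ids}) its derivative there is a nonzero multiple of $I_{2m+1}\ne0$. Hence (3) holds for all small $\eta$ outside a countable set.

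To obtain (4) for small $\eta\ne0$ it is enough to prove $\Rea\dot\kappa\ne0$. At $\eta=0$ the functions $\theta_0,\theta_1,\theta_2$ are supported in $r<2$. For $r\ge2$ we have $K\theta_0=0$, and the stream functions of $\theta_1$ and $\theta_2$ are multiples of $\bar z^{-2}$ and $\bar z^{-4}$, where $z=re^{i\vartheta}$. There $\theta^*$ is a multiple of $z^{-2}$.

Call a function {\em exterior} if it is supported in $2\le r\le3$ and its velocity vanishes in $r\le2$. Because $\dot\lambda=0$, we have $\dot\zeta=0$ for $r\le2$. Therefore
$$
\dot\theta_1=Z_1'\zeta e^{2i\vartheta}=-\lambda^{-1}K\theta_1\cdot\nabla Z_1
$$
is exterior. Also $\dot{\cal N}=0$, since $I_5=0$, and so $\dot\theta^*=0$ for $r\le2$. Differentiating (\ref{landau}) we find
$$
\dot\theta_0=\frac2r\big(r|\zeta|^2Z_1'\big)'=\frac{2|E_2|^2}r\big(r^{-5}Z_1'\big)',
$$
which is exterior, and
$$
(\gamma_*-2i\tau_*-L)\dot\theta_2=S:=-K\theta_2\cdot\nabla Z_1-K\theta_1\cdot\nabla\dot\theta_1 .
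$$
We integrate by parts until $Z_1$ is undifferentiated and count the homogeneity of the remaining factors. By (\ref{mom}), this shows that $\langle z^{-4},S\rangle$ is a linear combination of $I_9$ and $I_{11}$, hence zero. As $S$ has mode $4$, it is exterior. Then $LS=0$, so $\dot\theta_2$ is a multiple of $S$ and is exterior as well. It follows that
$$
\dot\kappa=-\big\langle\theta^*,\ K\theta_1\cdot\nabla\dot\theta_0+K\theta_0\cdot\nabla\dot\theta_1+K\bar\theta_1\cdot\nabla\dot\theta_2+K\theta_2\cdot\nabla\dot{\bar\theta}_1\big\rangle .
$$
The second term vanishes because $K\theta_0=0$ for $r\ge2$. The third vanishes because $K\bar\theta_1\cdot\nabla\theta^*$ is a multiple of $\nabla^\perp z^{-2}\cdot\nabla z^{-2}=0$ there. The fourth is a multiple of $I_{11}=0$, again by homogeneity. The first term gives
$$
\dot\kappa=\frac{2\pi\lambda E_2^2}{\cal N}\int r^{-4}\dot\theta_0'\,dr,\qquad\int r^{-4}\dot\theta_0'\,dr=576|E_2|^2\int r^{-13}Z_1dr .
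$$
The last integral equals $14I_{13}$, which is real and nonzero. By (\ref{norm}) the prefactor tends to $-(1+i\sqrt3)/(4\sqrt3)$ as $A\to\infty$. Thus $\Rea\dot\kappa\ne0$ for large $A$. $\quad\Box$

\section{Time periodic solutions}

We now realize a driven oscillator as the equation of particle paths near $x_0$. The data are a number $F>0$, a function $\varphi\in C_0^\infty(\{(q,y):y>1\})$, and a function $h\in C_0^\infty(\R^2)$ whose moments of order zero and one vanish. We put $Y_1=\partial_q^2\varphi$ and $k(q)=4(KY_1)_2(q,0)$. The oscillator is
\be\label{model}
\frac{dq}{ds}=p-\frac F{\sqrt3}\cos s,\qquad\frac{dp}{ds}=F\cos s-\frac F{\sqrt3}\sin s+k(q).
\ee

\begin{prop}\label{per}
Let ${\cal K}$ be a closed ball in the $(q,p)$ plane and let $\delta>0$. There exist $A,\ell,\gamma>0$ and $f\in C_0^\infty(\R^2)$ with zero mean such that, for all small $\nu>0$, equation (\ref{ns}) has a smooth solution of finite energy and of period $2\pi/\tau$, $\tau=\tau(\nu)$, with the following properties.
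\begin{enumerate}
\item[(1)] $|\gamma-\frac{\sqrt3}2|+|\tau-\frac12|\le\delta$, and $\|\nabla u\|_\infty+\|\omega\|_1+\|\omega\|_\infty$ is bounded independently of $t$ and $\nu$.
\item[(2)] In the variables $s=\tau t$, $q=x_1/\ell$, $p=2A(x_2-1)/\ell$, the right-hand sides of $\dot x=u(t,x)$ and of (\ref{model}) differ by at most $\delta$ in $C^1({\cal K})$, for all $s$.
\item[(3)] On ${\cal K}$ we have $g=-\gamma A+A^{-4}h(q,p)$.
\end{enumerate}
\end{prop}

\pf We take the vortex of Proposition \ref{vortex} with $A$ large, then an amplitude $a$ that is small depending on $A$, and then any $\nu\le a^4$. Constants $C_0$ depend only on $F,\varphi,h,{\cal K}$. Constants $C$ and the symbols $O(\cdot)$ may also depend on $A$. None depends on $a$ or $\nu$. All functions are $2\pi$-periodic in $s$, and norms include the supremum over $s$. We write $\lla\cdot,\cdot\rra$ for the average of $\langle\cdot,\cdot\rangle$ over $s$.

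\medskip
\noindent{\em The force and an approximate solution.} Set
$$
\gamma=\gamma_*+a^2\Rea\kappa,\qquad\ell=\frac{4\sqrt3Aa}F,\qquad X=(q,y)=\frac{x-x_0}\ell ,
$$
and define $g=\gamma Z+g_1(X)$, where
$$
g_1=y\partial_qY_1+\gamma A^{-1}Y_1+A^{-2}KY_1\cdot\nabla Y_1+A^{-4}h(q,2Ay).
$$
Each term of $g_1$, and $Z$, has vanishing moments of order zero and one. So $g=\nabla^\perp\cdot f$ for some $f\in C_0^\infty$ with zero mean. Property (3) holds for large $A$ and small $a$.

The amplitude $b>0$ and the frequency $\tau$ of the oscillation are unknown. We describe them by a complex number $\beta$ in the disc ${\cal D}=\{|\beta|\le\frac12|\Rea\kappa|\}$ through
\be\label{beta}
\gamma-i\tau-\lambda-\kappa b^2=a^2\beta .
\ee
Then $b^2/a^2=1-\Rea\beta/\Rea\kappa\in[\frac12,\frac32]$ and $\tau=\tau_*+O(a^2)$. Put
$$
\Theta_1=2\Rea(\theta_1e^{-is}),\qquad\Theta_2=\theta_0+2\Rea(\theta_2e^{-2is}),\qquad\Psi=\theta^*e^{is},
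$$
and ${\cal L}=\tau_*\partial_s+\gamma_*-L$. By (\ref{landau}),
\be\label{hier}
{\cal L}\Theta_1=0,\qquad{\cal L}\Theta_2=\tfrac12B(\Theta_1,\Theta_1),\qquad\lla\Psi,B(\Theta_1,\Theta_2)\rra=\kappa .
\ee
Define $d_1(s),d_2(s)$ by $(d_1,d_2/A)=b\ell^{-1}K\Theta_1(s,x_0)$. By Proposition \ref{vortex} (2), they are bounded by $C_0$ together with their derivatives, and as $A\to\infty$
\be\label{d}
2d_1=-\frac ba\frac F{\sqrt3}\cos s+o(1),\qquad4d_2=\frac ba\Big(F\cos s-\frac F{\sqrt3}\sin s\Big)+o(1).
\ee
We introduce two correctors by
$$
Y_2=-d_1Y_1/y,\qquad y\partial_qY_3=-(\tau\partial_s+\gamma+d_1\partial_q)Y_2-d_2\partial_yY_1 .
$$
The last right-hand side has zero integral in $q$, so we can take $Y_3$ compactly supported. Let $Y=A^{-1}Y_1+A^{-2}Y_2+A^{-3}Y_3$, regarded as a function of $x$ through $X$, and let
$$
\tilde\omega=Z+b\Theta_1+Y,\qquad\tilde u=K\tilde\omega .
$$
Then $\|\tilde u-U\|_\infty\le Ca$ and $\|\nabla\tilde u\|_\infty\le C_0A$. On bounded sets of the $X$ plane, Taylor's formula at $x_0$ gives
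\be\label{local}
\ell^{-1}\tilde u=(Ay+d_1,\ d_2/A)+(KY)(X)+O(a)\quad\text{in }C^1,
\ee
where $KY$ is computed in the variable $X$.

The residual $(\tau\partial_s+\tilde u\cdot\nabla+\gamma-\nu\Delta)\tilde\omega-g$ is a sum $R_0+R_1$. The part $R_0$ comes from $Z+b\Theta_1$ and $\gamma Z$. It is supported in $\supp\nabla Z$, which does not contain $x_0$, and it is $O(a^2)$ in $C^1$ because ${\cal L}\Theta_1=0$. The part $R_1$ comes from $Y$ and $g_1$ and is supported in $|X|\le C_0$. By (\ref{local}) and the choice of $g_1,Y_2,Y_3$, the terms of orders $1$, $A^{-1}$ and $A^{-2}$ cancel. Thus
\be\label{res}
|R_1|+|\nabla_XR_1|\le C_0A^{-3},\qquad\|R_0+R_1\|_{5/4}\le Ca^{8/5}.
\ee

\medskip
\noindent{\em A linear problem.} Let ${\cal V}$ be the set of continuous divergence-free fields $v(s,x)$ with $|v|\le\ell$. For $v\in{\cal V}$ and $\beta\in{\cal D}$, let ${\cal T}$ be the inverse of $\tau\partial_s+(\tilde u+v)\cdot\nabla+\gamma-\nu\Delta$ on periodic functions. It satisfies $\|{\cal T}H\|_r\le\|H\|_r/\gamma$ for $1\le r\le\infty$. We look for a real $w$, continuous in $s$ with values in $L^{5/4}$, and for $z\in{\mathbb C}$, such that
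\be\label{lp}
w={\cal T}\big[H-Kw\cdot\nabla\tilde\omega+2\Rea(z\theta_1e^{-is})\big],\qquad\lla\Psi,w\rra=0 .
\ee
We claim that for small $a$
\be\label{apr}
\|w\|_{5/4}+|z|\le C\|H\|_{5/4}.
\ee
If not, there is a sequence of solutions with $a_n\to0$, $\|w_n\|_{5/4}+|z_n|=1$ and $H_n\to0$. The fields $Kw_n$ are bounded in $L^{10/3}$. The equation makes $w_n$ weakly equicontinuous in $s$, and $K:L^{5/4}\to L^{5/4}_{loc}$ is compact. Along a subsequence, therefore, $z_n\to z$, $w_n\rightharpoonup w$, and $Kw_n\to Kw$ in $L^{5/4}_{loc}$, uniformly in $s$. The term $Kw_n\cdot\nabla Y$ tends to zero in $L^1$, because $\|\nabla Y\|_{10/7}\to0$. Hence
$$
{\cal L}w=2\Rea(z\theta_1e^{-is}),\qquad\lla\Psi,w\rra=0 .
$$
Pairing with $\Psi$ gives $z=0$. Expanding in Fourier series in $s$ and $\vartheta$ and using Proposition \ref{vortex} (3) gives $w=0$. But then (\ref{lp}) implies
$$
\gamma\|w_n\|_{5/4}\le o(1)+\|Kw_n\|_{10/3}\|\nabla Y\|_2\le o(1)+C_0A^{-1}\|w_n\|_{5/4},
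$$
a contradiction for large $A$. This proves (\ref{apr}). For $\nu>0$ the operator $w\mapsto{\cal T}(Kw\cdot\nabla\tilde\omega)$ is compact, so (\ref{lp}) is a Fredholm problem of index zero. By (\ref{apr}) it has a unique solution.

We take $H=-R_0-R_1$, so that $\|w\|_{5/4}+\|Kw\|_{10/3}+|z|\le Ca^{8/5}$. To get sharper bounds we split $w={\cal T}H_0+{\cal T}H_1$, where
$$
H_0=-R_0-Kw\cdot\nabla(Z+b\Theta_1)+2\Rea(z\theta_1e^{-is}),\qquad H_1=-R_1-Kw\cdot\nabla Y .
$$
Both are compactly supported and belong to $L^{10/3}$, so $M=\|Kw\|_\infty$ is finite. We have
$$
\|H_0\|_1+\|H_0\|_{10/3}\le Ca^{8/5},\qquad\|H_1\|_r\le C_0\ell^{2/r}\Big(A^{-3}+\frac M{A\ell}\Big).
$$
The standard inequalities $\|K\theta\|_\infty\le C_0(\|\theta\|_1+\|\theta\|_{10/3})$ and $\|K\theta\|_\infty^2\le C_0\|\theta\|_1\|\theta\|_\infty$ give $M\le Ca^{8/5}+C_0(\ell A^{-3}+M/A)$. Thus $M\le C_0\ell A^{-3}$. In turn $\|H_0\|_4\le Ca$ and $\|H_1\|_4\le C_0\ell^{1/2}A^{-3}$. Since $[K\theta]_{1/2}\le C_0\|\theta\|_4$, we arrive at
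\be\label{wb}
\|Kw\|_\infty\le C_0\ell A^{-3},\qquad[Kw]_{1/2}\le C_0\ell^{1/2}A^{-3}.
\ee
In particular $Kw\in{\cal V}$.

\medskip
\noindent{\em The fixed point.} Let $\pi_{\cal D}$ be the radial retraction of ${\mathbb C}$ onto ${\cal D}$, and give ${\cal V}$ the topology of locally uniform convergence. The map
$$
(v,\beta)\mapsto\Big(Kw,\ \pi_{\cal D}\big(\beta-\frac z{a^2b}\big)\Big)
$$
sends ${\cal V}\times{\cal D}$ into itself. Its image is relatively compact by (\ref{wb}) and the equicontinuity in $s$. It is continuous, since limits of solutions of (\ref{lp}) are solutions and these are unique. The Schauder-Tychonoff theorem gives a fixed point.

At the fixed point let $\omega=\tilde\omega+w$ and $\theta=\omega-Z=b\Theta_1+\rho$. Then $\rho=Y+w$ satisfies $\|\rho\|_{5/4}\le Ca^{8/5}$, and
\be\label{full}
(\tau\partial_s+\gamma-L)\theta=\tfrac12B(\theta,\theta)+g_1+\nu\Delta\omega+2\Rea(z\theta_1e^{-is}).
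\ee
We have to show that $z=0$. Let ${\cal S}$ be the class of smooth functions with $|\nabla^j\psi|\le C_j(1+|x|)^{-1-j}$ for all $j$. It contains $\theta^*$. The identity $K\theta\cdot\nabla\theta=\nabla^\perp\cdot{\rm div}(K\theta\otimes K\theta)$ gives
\be\label{bil}
|\langle\psi,B(\theta,\theta')\rangle|\le C_\psi\|\theta\|_{5/4}\|\theta'\|_{5/4},\qquad\psi\in{\cal S}.
\ee
For $\Phi\in C_0^\infty$, the transpose of $B(\Phi,\cdot)$ is $\psi\mapsto K\Phi\cdot\nabla\psi+\Delta^{-1}(\nabla^\perp\psi\cdot\nabla\Phi)$. It preserves ${\cal S}$, because $\nabla^\perp\psi\cdot\nabla\Phi$ has compact support and zero integral. Hence $\lla\Psi,B(\Theta_1,\cdot)\rra=\lla\Psi_0,\cdot\rra$, where $\Psi_0$ is the sum of a radial function independent of $s$ and of $e^{2is}$ times a function of mode $-4$, both in ${\cal S}$. By Proposition \ref{vortex} (3) there is a $\Psi_1$ of the same form with $\lla\Psi_1,{\cal L}\,\cdot\rra=\lla\Psi_0,\cdot\rra$. (That its components lie in ${\cal S}$ follows by bootstrapping in the transposed equation.)

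We pair (\ref{full}) with $\Psi_1$. The term with $z$ drops out on averaging over $s$. The term $g_1$ contributes $O(\ell^3)$, since it has zero integral. The viscous term is $O(a^4)$, and replacing $(\tau,\gamma)$ by $(\tau_*,\gamma_*)$ costs $O(a^3)$. Using (\ref{hier}) and (\ref{bil}) we get
$$
\begin{aligned}
\lla\Psi,B(\Theta_1,\rho)\rra=\lla\Psi_1,{\cal L}\theta\rra&=\tfrac12b^2\lla\Psi_1,B(\Theta_1,\Theta_1)\rra+O(a^{13/5})\\
&=\kappa b^2+O(a^{13/5}).
\end{aligned}
$$
Next we pair (\ref{full}) with $\Psi$. Now $g_1$ and $B(\Theta_1,\Theta_1)$ drop out on averaging, and $B(\rho,\rho)$ contributes $O(a^{16/5})$. By (\ref{beta}),
$$
z=(\gamma-i\tau-\lambda)\big(b+O(a^{8/5})\big)-\kappa b^3+O(a^{16/5})=a^2b\beta+O(a^{16/5}).
$$
So $\beta-z/(a^2b)=O(a^{1/5})$ lies in ${\cal D}$, where $\pi_{\cal D}$ is the identity. The fixed point equation gives $z=0$ and $\beta=O(a^{1/5})$. In particular $b/a=1+O(a^{1/5})$.

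Thus $\omega(\tau t,x)$ solves (\ref{vort}), and it is smooth by parabolic regularity. Because $\omega={\cal T}g$, we have $\|\omega\|_r\le\|g\|_r/\gamma$, and $\omega$ has zero integral and a finite first moment. Hence $u=K\omega$ has finite energy and solves (\ref{ns}).

\medskip
\noindent{\em The particle paths.} The number $M_1=\|\nabla Kw\|_\infty$ is finite, because $\nu>0$. By (\ref{res}) and (\ref{wb}), $\|H_1\|_{(\ell)}\le C_0A^{-3}$ and $\|H_0\|_{(1)}\le Ca^{1/2}$. We apply Lemma \ref{lin} to ${\cal T}H_1$ and to ${\cal T}H_0$, with $\Lambda=C_0A+M_1$:
$$
M_1\le(C_0A^{-3}+Ca^{1/2})(C_0A+M_1).
$$
So $M_1\le C_0A^{-2}$, which completes (1). In the variables of (2) the paths obey $dq/ds=u_1/(\ell\tau)$ and $dp/ds=2Au_2/(\ell\tau)$, and $y=p/(2A)$. By (\ref{wb}) and the bound on $M_1$, the contributions of $Kw$, $Y_2$ and $Y_3$ are at most $C_0/A$ in $C^1({\cal K})$. By (\ref{local}), what remains is
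$$
\frac1\tau\Big(\frac p2+d_1+\frac1A(KY_1)_1\big(q,\tfrac p{2A}\big),\ \ 2d_2+2(KY_1)_2\big(q,\tfrac p{2A}\big)\Big)+O(a).
$$
In view of (\ref{d}), this is within $\delta$ of (\ref{model}) if $A$ is large and then $a$ is small. $\quad\Box$

\section{Long time averages and the inviscid limit}

\begin{thm}\label{upper}
Let $\gamma>0$ and $f\in W^{1,1}(\R^2)\cap W^{1,\infty}(\R^2)$, and assume $[g]_\sigma<\infty$ for some $0<\sigma\le1$. Let $G$ and $\alpha$ be given by (\ref{alpha}). For every $\nu>0$ and every divergence-free $u_0\in L^2(\R^2)$,
$$
\limsup_{t\to\infty}\nu\|\nabla\omega(t)\|_2^2\le\frac{CG^2}{\alpha\gamma}\Big(\frac\nu\gamma\Big)^\alpha ,
$$
with an absolute constant $C$. The same bound holds for $\chi(\nu)$.
\end{thm}

\pf Let $\Lambda=\gamma/\alpha$. By Theorem \ref{reg}, $\|\nabla u(t)\|_\infty\le\Lambda$ for all $t\ge t_0$, for some $t_0$. Let $S(t,t')$ be the solution operator of $\partial_t+u\cdot\nabla-\nu\Delta$. For $t-s\ge t_0$ we have
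$$
\begin{gathered}
\|\nabla S(t,t-s)\theta\|_2\le e^{\Lambda s}\|\nabla\theta\|_2,\\
\sqrt\nu\,\|\nabla S(t,t-s)\theta\|_2\le2(\Lambda+s^{-1})^{1/2}\|\theta\|_2 .
\end{gathered}
$$
The first inequality is the energy estimate for the gradient. For the second, the $L^2$ balance bounds the time integral of the squared norm of the gradient by $\|\theta\|_2^2/(2\nu)$, and we use the first inequality on the last time interval of length $\min(s,1/\Lambda)$.

Because $\|g(\cdot+y)-g\|_2^2\le2\|g\|_1[g]_\sigma|y|^\sigma$, the mollification $g_\delta$ of $g$ at scale $\delta$ satisfies $\|g-g_\delta\|_2+\delta\|\nabla g_\delta\|_2\le CG\delta^{\sigma/2}$. We take $\delta=e^{\Lambda(s-s_*)}$, where $e^{-\Lambda s_*}=(\nu/\Lambda)^{1/2}$. We apply the first inequality to $g_\delta$ and the second to $g-g_\delta$, or else the second to $g$. This gives
$$
\sqrt\nu\,\|\nabla S(t,t-s)g\|_2\le CG(\Lambda+s^{-1})^{1/2}\min(1,\delta^{\sigma/2}).
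$$
Since $\sigma\Lambda\ge4\gamma$, we have $e^{-\gamma s}\min(1,\delta^{\sigma/2})\le e^{-\gamma s_*}e^{-\gamma|s-s_*|}$. In the formula
$$
\omega(t)=e^{-\gamma(t-t_0)}S(t,t_0)\omega(t_0)+\int_0^{t-t_0}e^{-\gamma s}S(t,t-s)g\,ds
$$
the gradient of the first term tends to zero in $L^2$. Therefore
$$
\limsup_{t\to\infty}\sqrt\nu\,\|\nabla\omega(t)\|_2\le CG\Lambda^{1/2}\gamma^{-1}e^{-\gamma s_*}=CG\Lambda^{1/2}\gamma^{-1}(\nu/\Lambda)^{\alpha/2}.
$$
Squaring and using $\Lambda\ge\gamma$ proves the theorem. $\quad\Box$

\medskip
\noindent{\bf Remark.} The assumption $f\in W^{1,1}\cap W^{1,\infty}$ alone gives no power law. If $g$ is radial, then $\omega=(\gamma-\nu\Delta)^{-1}g$ is a steady solution. Hence $\chi(\nu)$ is at least a constant times the integral of $|\hat g|^2$ over $\gamma\le\nu|\xi|^2\le4\gamma$. A power law then forces $g\in H^s$ for some $s>0$, and this fails for $f=\phi(|x|)x^\perp$ with suitable $\phi\in C_0^1(0,\infty)$.

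\medskip
For the lower bound we need a chaotic instance of (\ref{model}). The substitution
$$
q=Q-F\cos s,\qquad p=P+\tfrac{2F}{\sqrt3}\cos(s-\tfrac\pi3)
$$
turns (\ref{model}) into $Q'=P$, $P'=k(Q-F\cos s)$. At the times $s_j=\frac\pi3-j\pi$ we use the coordinates
$$
\xi=(\xi_1,\xi_2)=\big(Q-\tfrac\pi3P,\ Q+\tfrac{2\pi}3P\big),
$$
with the maximum norm. For an integer $N\ge4$ let ${\cal R}=[0,3N]^2$, ${\cal R}'=[-1,3N+1]^2$, and
$$
T(\xi)=(2\xi_1-\xi_2+10N\sin2\pi\xi_1,\ \xi_1).
$$

\begin{lemma}\label{kick}
There exist $F,\varphi,h,{\cal K}$ and $\delta>0$, with $h\ge0$ on ${\cal K}$, such that every system within $\delta$ of (\ref{model}) in $C^1({\cal K})$ has the following properties, for all $j\ge0$.
\begin{enumerate}
\item[(a)] Paths that are in ${\cal R}'$ at time $s_j$ stay in ${\cal K}$, at distance at least $1$ from its boundary, during $[s_{j+1},s_j]$.
\item[(b)] The backward map $T_j$ from time $s_j$ to time $s_{j+1}$ is $70N$-Lipschitz on ${\cal R}'$, and $|T_j-T|\le\frac1{10}$ there.
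\item[(c)] If a path is in $[0,N]^2$ at both times $s_j$ and $s_{j+1}$, then between these times $h=0$ within distance $\frac1{10}$ of it.
\item[(d)] If $j$ is even, then $h=1$ within distance $\frac1{10}$ of every point that has coordinates $\xi\in{\cal R}$ with $\xi_2-\xi_1\ge3N-2$ at time $s_j$.
\end{enumerate}
\end{lemma}

\pf We first replace $k$ by $k_F(q)=c_N\sqrt F\sin2\pi q$, where $c_N=10N/\pi$, and let $F\to\infty$ with $F-\frac18$ an integer. On $[s_{j+1},s_j]$ consider
$$
J(s)=\sqrt F\int_{s_j}^se^{-2\pi iF\cos s'}ds' .
$$
By van der Corput's lemma $J$ is bounded independently of $F$. By stationary phase it converges, uniformly away from $s=-j\pi$, to a step function with jump $1$ at that point. The choice of $F$ cancels the phase $\pm\pi/4$. With $\tilde P=P-c_N\Ima(Je^{2\pi iQ})$ the system reads
$$
Q'=\tilde P+c_N\Ima(Je^{2\pi iQ}),\qquad\tilde P'=-2\pi c_N\Rea(Je^{2\pi iQ})\,Q' .
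$$
The right-hand side has linear growth. It converges boundedly for almost every $s$, locally uniformly in $(Q,\tilde P)$, together with its derivatives in these variables. Hence the flow converges in $C^1_{loc}$. In the limit $Q'=P$, and $P$ is constant except for a jump $c_N\sin2\pi Q$ at $s=-j\pi$. Then $\xi_1$ and $\xi_2$ are the positions at the preceding and the following kick, and the backward map is $T$. Its Lipschitz constant is at most $3+20\pi N\le66N$. So (b) holds with room to spare for large $F$.

Consider a path as in (c). Near the kick, $P$ is bounded independently of $F$ and $\cos(s-\frac\pi3)\le\frac34$. Away from the kick, $|P|\le N/\pi+o(1)$. Thus $p\le2F/\sqrt3+N/\pi+\frac1{10}$ along the path when $F$ is large. At a point as in (d), $p\ge2F/\sqrt3+(3N-2)/\pi$. We fix such an $F$ and a ball ${\cal K}$ for which (a) holds with distance $2$. We choose $h\ge0$ on ${\cal K}$, equal there to $0$ for $p\le2F/\sqrt3+N/2$ and to $1$ for $p\ge2F/\sqrt3+2N/3$. We extend $h$ outside ${\cal K}$ so that its moments of order zero and one vanish. Then (c) and (d) hold with room to spare.

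All four properties persist under small $C^1$ perturbations. It remains to check that the functions $k=4\partial_q^3\Delta^{-1}\varphi(\cdot,0)$ are dense in $C^1$ on any compact interval. If a compactly supported distribution $\mu$ on the line annihilates them all, then $\partial_q^3\Delta^{-1}(\mu\otimes\delta_{y=0})=0$ for $y>1$. The Fourier transform of this function in $q$ is a nonzero multiple of $\eta|\eta|e^{-|\eta|y}\hat\mu(\eta)$, so $\mu=0$. The Hahn-Banach theorem concludes the proof. $\quad\Box$

\begin{thm}\label{lower}
For every $\gamma>0$ and $\epsilon>0$ there exist a time independent $f\in C_0^\infty(\R^2)$ with zero mean and $\nu_0>0$ with the following property. For every $0<\nu\le\nu_0$, equation (\ref{ns}) has a smooth time periodic solution of finite energy such that
$$
\nu\|\nabla\omega(t)\|_2^2\ge\nu^\epsilon\qquad\text{for all }t .
$$
In particular $\chi(\nu)\ge\nu^\epsilon$.
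\end{thm}

\pf We may assume $\epsilon<1$. We fix $N$ so large that
\be\label{N}
1-\Big(1-\frac\epsilon2\Big)\frac{\log N-6}{\log(70N)}\le\frac{3\epsilon}4 .
\ee
We take the data of Lemma \ref{kick} and the force, damping and solutions of Proposition \ref{per}. Decreasing $\delta$, we may assume that the half period $t_*=\pi/\tau$ satisfies $5\le\gamma t_*\le6$. From now on constants are independent of $\nu$.

Call an arc in ${\cal R}$ a {\em crossing} if it joins the sides $\xi_1=0$ and $\xi_1=3N$. For $0\le i<3N$ let $S_i$ be the strip $\{\xi\in{\cal R}:i+\frac14\le\xi_1\le i+\frac34\}$. By (b), the first coordinate of $T_j$ exceeds $3N$ on the left side of $S_i$ and is negative on the right side. Its second coordinate lies in $[0,3N]$ on $S_i$. So, for each $i$, every crossing contains a subarc in $S_i$ whose image under $T_j$ is a crossing.

We start at time $s_0$ from a segment $\{\xi_2=\text{const}\}$ of ${\cal R}$, with $\xi_2\in[0,N]$, and denote by $\xi^j$ the position at time $s_j$. By induction, each word $(i_0,\dots,i_{n-1})$ determines a subinterval on which $\xi^j\in S_{i_j}$ for $j<n$, and whose image at time $s_n$ is a crossing. Different words of length $n$ give disjoint intervals. Let $n$ be the largest odd integer with
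$$
(70N)^n\le\nu^{-1/2+\epsilon/4},
$$
and let $n_0\ge2$ be a constant chosen below. Consider the $N^n$ words with all letters less than $N$. In the interval of each such word we select two points, by extending the word to length $n+n_0+1$. The point $x$ has the extension $(3N-1,0,\dots,0)$, and the point $x'$ has the extension $(0,0,\dots,0)$. The path of $x'$ is in $[0,N]^2$ at all times $s_j$, $j\le n+n_0$, so (c) applies to it throughout. The path of $x$ is in ${\cal R}$ at these times and satisfies the condition in (d) at time $s_{n+1}$.

We now apply (\ref{fk}) to $\theta=\omega+A$, over $n+n_0$ half periods. The source $g+\gamma A$ is bounded and equals $A^{-4}h\ge0$ on ${\cal K}$. Since $n=O(\log(1/\nu))$, the bound $\sqrt{2\nu}|W|\le\nu^{1/2-\epsilon/8}$ holds on this time interval outside an event of probability $O(\nu)$. Assume that it holds. The velocity is uniformly Lipschitz, so during one half period the noise displaces a path by at most $C\nu^{1/2-\epsilon/8}$. By (b) and induction, the random path stays within
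$$
C\nu^{1/2-\epsilon/8}(70N)^{n+n_0}=O(\nu^{\epsilon/8})
$$
of the deterministic one. For small $\nu$ both random paths therefore remain in ${\cal K}$, by (a). The one from $x'$ sees no source. The one from $x$ spends a fixed positive time in $\{h=1\}$ near $s_{n+1}$. As $\theta$ is uniformly bounded,
$$
\theta(x)-\theta(x')\ge e^{-\gamma t_*n}\big(c-Ce^{-5n_0}\big)-C\nu ,
$$
with $c>0$ and $C$ independent of $n_0$. We fix $n_0$ so that the bracket is at least $c/2$. Since $e^{-6n}\ge\nu^{1/2}$, the right-hand side is at least $ce^{-6n}/4$ for small $\nu$.

Thus the total variation of $\omega$ along each of the segments is at least a constant times $(Ne^{-6})^n$. We integrate over $\xi_2\in[0,N]$ and use the Schwarz inequality. The change of variables from $x$ to $\xi$ is affine and does not depend on $\nu$. By the choice of $n$ and (\ref{N}), at the phase $s_0$,
$$
\nu\|\nabla\omega\|_2^2\ge c'\nu(Ne^{-6})^{2n}\ge c''\nu^{3\epsilon/4}.
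$$
The inequality $\frac d{dt}\|\nabla\omega\|_2\le\|\nabla u\|_\infty\|\nabla\omega\|_2+\|\nabla g\|_2$ extends this bound, with a smaller constant, to the preceding period, and hence to all times. Finally, replacing $u(t,x)$ by $\mu u(\mu t,x)$ changes $(\gamma,\nu,f)$ into $(\mu\gamma,\mu\nu,\mu^2f)$, so the damping can be given any positive value. The constants are absorbed by $\nu^{-\epsilon/4}$ when $\nu$ is small. $\quad\Box$

\begin{thebibliography}{99}

\bibitem{bfz} R. Bai, C. Feng, H. Zhao, Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise, arXiv:2606.29352.

\bibitem{bernard} D. Bernard, Influence of friction on the direct cascade of the 2d forced turbulence, arXiv:chao-dyn/9904034.

\bibitem{bb} L. C. Berselli, L. Bisconti, On the existence of almost-periodic solutions for the 2D dissipative Euler equations, Rev. Mat. Iberoam. {\bf 31} (2015), 267--290.

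\bibitem{bf} H. Bessaih, B. Ferrario, Inviscid limit of stochastic damped 2D Navier-Stokes equations, arXiv:1212.0509.

\bibitem{cfms} \'A. Castro, D. Faraco, F. Mengual, M. Solera, A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation, arXiv:2404.15995.

\bibitem{cz} V. Chepyzhov, S. Zelik, Infinite energy solutions for dissipative Euler equations in $\R^2$, arXiv:1501.00684.

\bibitem{cde} P. Constantin, T. D. Drivas, T. M. Elgindi, Inviscid limit of vorticity distributions in the Yudovich class, Comm. Pure Appl. Math. {\bf 75} (2022), 60--82.

\bibitem{cr} P. Constantin, F. Ramos, Inviscid limit for damped and driven incompressible Navier-Stokes equations in $\R^2$, Comm. Math. Phys. {\bf 275} (2007), 529--551.

\bibitem{ctv} P. Constantin, A. Tarfulea, V. Vicol, Absence of anomalous dissipation of energy in forced two dimensional fluid equations, arXiv:1305.7089.

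\bibitem{gsz} R. Graham, M. Schlautmann, P. Zoller, Dynamical localization of atomic-beam deflection by a modulated standing light wave, Phys. Rev. A {\bf 45} (1992), R19.

\bibitem{js} D. D. Joseph, D. H. Sattinger, Bifurcating time periodic solutions and their stability, Arch. Rational Mech. Anal. {\bf 45} (1972), 79--109.

\bibitem{ky} J. Kennedy, J. A. Yorke, Topological horseshoes, Trans. Amer. Math. Soc. {\bf 353} (2001), 2513--2530.

\bibitem{knv} A. Kiselev, F. Nazarov, A. Volberg, Global well-posedness for the critical 2D dissipative quasi-geostrophic equation, Invent. Math. {\bf 167} (2007), 445--453.

\bibitem{lm} K. L. Liss, J. C. Mattingly, The Batchelor spectrum for a deterministically driven passive scalar, arXiv:2603.08904.

\bibitem{mb} A. J. Majda, A. L. Bertozzi, {\em Vorticity and incompressible flow}, Cambridge University Press, 2002.

\bibitem{nam} K. Nam, E. Ott, T. M. Antonsen, P. N. Guzdar, Lagrangian chaos and the effect of drag on the enstrophy cascade in two-dimensional turbulence, Phys. Rev. Lett. {\bf 84} (2000), 5134--5137.

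\bibitem{tsang} Y.-K. Tsang, E. Ott, T. M. Antonsen, P. N. Guzdar, Intermittency in two-dimensional turbulence with drag, arXiv:cond-mat/0503424.

\bibitem{wagner} R. Wagner, Vanishing of long time average $p$-enstrophy dissipation rate in the inviscid limit of the 2D damped Navier-Stokes equations, arXiv:2306.05081.

\end{thebibliography}

\end{document}
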